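\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[H\"older symbolic dynamics]{H\"older symbolic dynamics for all discrete quotients of proper CAT(-1) spaces and all metric Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ux}{\underline x}
\newcommand{\uy}{\underline y}
\newcommand{\AAA}{\mathcal A}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\cost}{cost}

\begin{document}

\begin{abstract}
We prove that for every non-elementary discrete group of isometries of a proper $\CAT(-1)$ space, the non-wandering part of the geodesic flow is a H\"older factor, one-to-one on a residual set, of a suspension over an irreducible locally compact Markov shift. The roof function is H\"older and bounded away from zero and infinity. The group may have torsion and the quotient need not be compact. We deduce the Bernoulli property and, under a pressure gap at infinity, the Central Limit Theorem for equilibrium states. We also prove that every metric Anosov flow without fixed points has a Markov coding with H\"older roof function. The coding map can be taken H\"older if and only if the orbits are uniformly H\"older curves. This condition can fail, but it always holds after a change of metric.
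\end{abstract}

\maketitle

\section{Introduction}

A \emph{Markov coding} of a flow is a continuous semi-conjugacy from a suspension over a shift of finite type which is surjective, finite-to-one, and injective on a residual set. It is \emph{strong} if the roof function and the semi-conjugacy are H\"older. Pollicott \cite{Pol}, extending work of Bowen \cite{Bow}, constructed Markov codings for metric Anosov flows. Constantine, Lafont and Thompson \cite{CLT} showed that a strong coding exists if the flow is H\"older and has a suitable family of sections with H\"older return times and projections. They built such sections for the geodesic flow of a non-elementary group acting freely and convex cocompactly on a $\CAT(-1)$ space. In this paper, we replace their criterion by a necessary and sufficient condition, and we remove both freeness and convex cocompactness from their theorem on geodesic flows.

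The best previous criterion is due to Dilsavor and Thompson \cite{DT26}. They obtain a strong Markov coding for \emph{$C^\alpha$ metric Anosov flows}. In addition to hyperbolicity, these are required to satisfy $d(\phi_tx,\phi_ty)\le Ce^{k|t|}d(x,y)^\alpha$ for nearby $x,y$ and all $t$, and $C^{-1}|t|^{1/\alpha}\le d(y,\phi_ty)\le C|t|^\alpha$ for small $t$. Our first result says that only the last of these three inequalities is needed, and that none of them is needed for the roof function.

\begin{thmx}\label{t.anosov}
Let $(\phi_t)$ be a metric Anosov flow without fixed points on a compact metric space $(Y,d)$.
\begin{enumerate}
\item The flow has a Markov coding with H\"older roof function. In fact, the roof function of every Markov coding is cohomologous to a positive H\"older function.
\item The flow has a strong Markov coding if and only if there are $C,\gamma>0$ such that
\begin{equation}\label{e.orbits}
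d(y,\phi_ty)\le C|t|^\gamma\quad\text{for all }y\in Y,\ t\in\R.
\end{equation}
\item There is a metric $d'$, inducing the same topology, for which the flow is metric Anosov, is Lipschitz, and has a strong Markov coding. If $\varphi:Y\to\R$ is H\"older for $d$, then $\int_0^1\varphi\circ\phi_t\,dt$ is H\"older for $d'$.
\end{enumerate}
\end{thmx}

By (3), the usual consequences of a strong coding for H\"older potentials require no regularity assumption on the flow; see \S\ref{s.applications}.

Now let $\Gamma$ be a non-elementary discrete group of isometries of a proper $\CAT(-1)$ space $X$. Let $\Omega$ be the quotient by $\Gamma$ of the space of geodesics with both endpoints in the limit set. In this generality, the geodesic flow $(g_t)$ on $\Omega$ is not metric Anosov: the space need not be compact, and cusps or torsion can destroy expansivity. Codings by countable alphabets are known for special classes, such as Schottky groups with parabolics \cite{DP}, groups acting on trees \cite{BPP}, and, up to a set of measure zero, geometrically finite hyperbolic manifolds \cite{LP}. For hyperbolic groups, possibly with torsion, Tanaka \cite{Tan} and Cantrell and Tanaka \cite{CT} obtained bounded-to-one codings from Cannon's automaton. Tanaka points out that it is unclear whether his coding is one-to-one over a residual set. General non-compact quotients have been studied without symbolic dynamics, using Patterson--Sullivan theory \cite{BPP,DT23} or specification \cite{CTW}.

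We say that a point \emph{recurs to} a set if its orbit meets the set at arbitrarily large positive times and at arbitrarily large negative times. The following is our main result.

\begin{thmx}\label{t.main}
Let $\Gamma$ be any non-elementary discrete group of isometries of a proper $\CAT(-1)$ space. There exist an irreducible locally compact Markov shift $\Sigma$ on a countable alphabet, a H\"older roof function $\rho$ bounded away from zero and infinity, and a H\"older, proper, surjective semi-conjugacy $\hat\pi:\Sigma^\rho\to\Omega$ with the following properties.
\begin{enumerate}
\item For each compact $E\subset\Omega$, the number of preimages of a point which recurs to $E$ is bounded by a constant depending only on $E$.
\item There is a non-empty open set $O\subset\Omega$ such that every point which recurs to $O$ has exactly one preimage. In particular, $\hat\pi$ is injective on a residual set.
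\item The alphabet is finite if and only if $\Omega$ is compact. In that case $\hat\pi$ is an irreducible strong Markov coding.
\end{enumerate}
\end{thmx}

Item (3) contains \cite[Theorem B]{CLT} and extends it to groups with torsion. In the non-compact case, we assume no lower curvature bound, no bound on the injectivity radius, and no finiteness property of $\Gamma$. The statement is modeled on that of Lima and Sarig \cite{LS} for smooth three-dimensional flows, but here every orbit is coded.

The proof does not use sections. We adapt the shortlex automaton of hyperbolic group theory \cite{Can,Eps} to a graph on which $\Gamma$ acts freely, but not necessarily cocompactly. The new step is to add to this graph one orbit of long edges, each slightly cheaper than the path it bypasses. We choose such an edge so that all minimal paths with endpoints in a certain open set are forced through it. This bottleneck synchronizes the automaton, and gives (2).

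One would like to omit condition \eqref{e.orbits} from Theorem \ref{t.anosov}, and to have all fibers finite in Theorem \ref{t.main}. Neither is possible. The first item below confirms a doubt raised in the introduction of \cite{CLT}.

\begin{thmx}\label{t.sharp}
\begin{enumerate}
\item There is a transitive metric Anosov flow without fixed points which has no strong Markov coding.
\item There is a non-elementary torsion-free discrete group of isometries of a proper $\CAT(-1)$ space for which $\Omega$ is not the image of any suspension over a countable Markov shift under a proper, continuous, finite-to-one map.
\end{enumerate}
\end{thmx}

Theorem \ref{t.main} makes the theory of countable Markov shifts available for these geodesic flows. For a bounded continuous $\varphi:\Omega\to\R$, let $P(\varphi)$ be the supremum of $h_\mu+\int\varphi\,d\mu$ over invariant probability measures. An \emph{equilibrium state} is a measure attaining it. Let $P_\infty(\varphi)$ be the supremum of $\limsup_n(h_{\mu_n}+\int\varphi\,d\mu_n)$ over sequences of invariant probability measures with $\mu_n(E)\to0$ for every compact $E$.

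\begin{corx}\label{c.applications}
In the setting of Theorem \ref{t.main}, let $\varphi:\Omega\to\R$ be bounded and H\"older, with $P(\varphi)<\infty$.
\begin{enumerate}
\item There is at most one equilibrium state $\mu_\varphi$. If it exists, it is fully supported, and the flow is either Bernoulli or the product of a Bernoulli flow and a rotation with respect to $\mu_\varphi$.
\item If $\mu_\varphi$ exists and the translation lengths of $\Gamma$ do not lie in a discrete subgroup of $\R$, then the flow is Bernoulli with respect to $\mu_\varphi$.
\item If $P_\infty(\varphi)<P(\varphi)$, then $\mu_\varphi$ exists, and every bounded H\"older function satisfies the Central Limit Theorem, possibly with zero variance.
\end{enumerate}
\end{corx}

Existence and uniqueness of equilibrium states on non-compact $\CAT(-1)$ quotients were proved by other methods, under various hypotheses, in \cite{DT23,CTW}. The point of Corollary \ref{c.applications} is the Bernoulli property and the limit theorem.

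In \S\ref{s.prelim}, we collect background and prove two lemmas. We prove Theorem \ref{t.anosov} in \S\ref{s.anosov} and, independently, Theorem \ref{t.main} in \S\ref{s.paths}. The examples of Theorem \ref{t.sharp} are in \S\ref{s.examples}, and the applications are in \S\ref{s.applications}.

\section{Preliminaries}\label{s.prelim}

\subsection{Flows and Whitney functions}

Let $(\phi_t)$ be a continuous flow without fixed points on a compact metric space $(Y,d)$. We write $d_\tau(x,y)=\max_{0\le t\le\tau}d(\phi_tx,\phi_ty)$. The functions in the next lemma are the ones Whitney \cite{Whi} used to construct local sections.

\begin{lem}\label{l.whitney}
There are $\tau,\alpha,K>0$ and continuous functions $\theta_p:Y\to\R$, for $p\in Y$, with $\theta_p(p)=0$ and the following properties.
\begin{enumerate}
\item $|\theta_p(x)-\theta_p(y)|\le Kd_\tau(x,y)$ for all $x,y$.
\item If $d(y,p)\le\alpha$, then $s\mapsto\theta_p(\phi_sy)$ has derivative at least $1$ on $[-\alpha,\alpha]$.
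\item If $d(y,p)\le\alpha$, $\theta_p(x)=\theta_p(y)$ and $|w|\le\alpha$, then $|w|\le Kd_\tau(x,\phi_wy)$.
\end{enumerate}
\end{lem}

\begin{proof}
A limit of periodic points with periods tending to zero would be fixed. Hence there is $\tau>0$ with $\kappa:=\min_zd(z,\phi_\tau z)>0$. Let
\[
\theta_p(y)=\frac2\kappa\int_0^\tau\big(d(\phi_ty,p)-d(\phi_tp,p)\big)\,dt.
\]
Then (1) holds with $K=2\tau/\kappa$. With $z=\phi_sy$, the derivative in (2) is
\[
\tfrac2\kappa\big(d(\phi_\tau z,p)-d(z,p)\big)\ge\tfrac2\kappa\big(\kappa-2d(z,p)\big).
\]
This is at least $1$ if $\alpha$ is small enough to ensure $d(z,p)\le\kappa/4$. In (3), we have $|w|\le|\theta_p(\phi_wy)-\theta_p(y)|=|\theta_p(\phi_wy)-\theta_p(x)|$ by (2), and we apply (1).
\end{proof}

Applying (3) with $x=y=p$ along an orbit, we see that
\begin{equation}\label{e.nodrift}
\text{if $|w|\le\alpha$ and $d(\phi_ty,\phi_{t+w}y)\to0$ as $t\to+\infty$ or as $t\to-\infty$, then $w=0$.}
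\end{equation}

\subsection{Markov shifts and suspension flows}

A \emph{Markov shift} $\Sigma$ is the space of bi-infinite paths $\ux=(x_n)$ in a countable directed graph, with the left shift $\sigma$. The alphabet is the set of edges, and the metric is $d(\ux,\uy)=2^{-\min\{|n|:x_n\ne y_n\}}$. The shift is \emph{irreducible} if the graph is strongly connected, and \emph{of finite type} if the graph is finite. It is locally compact if all degrees are finite.

For a continuous $\rho$ bounded away from zero and infinity, $\Sigma^\rho$ is obtained from $\{(\ux,t):0\le t\le\rho(\ux)\}$ by identifying $(\ux,\rho(\ux))$ with $(\sigma\ux,0)$. It carries the unit speed vertical flow. A semi-conjugacy to a flow $(\phi_t)$ has the form $\hat\pi(\ux,t)=\phi_t\pi(\ux)$, where $\pi(\sigma\ux)=\phi_{\rho(\ux)}\pi(\ux)$. We call a map $f$ from $\Sigma^\rho$ to a metric space \emph{H\"older} if there are $C,\gamma>0$ with
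\[
d\big(f(\ux,s),f(\uy,t)\big)\le C\big(d(\ux,\uy)+|s-t|\big)^\gamma\quad\text{whenever }x_0=y_0.
\]
When $\rho$ is H\"older and $f$ has bounded image, this is the same as H\"older continuity in the Bowen--Walters metric \cite{BW}.

\subsection{$\CAT(-1)$ spaces and discrete groups}\label{s.groups}

Let $X$ be a proper $\CAT(-1)$ space; see \cite{BH} for background. The space $GX$ of isometric embeddings $c:\R\to X$ carries the flow $g_tc=c(\cdot+t)$ and the metric
\[
d_{GX}(c,c')=\int_{-\infty}^\infty d(c(s),c'(s))e^{-2|s|}\,ds.
\]
We have $d_{GX}(g_sc,g_tc')\le e^{2|s|}d_{GX}(c,c')+|s-t|$, and the map $c\mapsto c(0)$ is proper.

Let $\Gamma$ be a discrete group of isometries which is \emph{non-elementary}, meaning that its limit set $\Lambda\subset\partial X$ has at least three points. Let $\Lambda^{(2)}$ be the set of pairs of distinct points of $\Lambda$, and let $\tilde\Omega\cong\Lambda^{(2)}\times\R$ be the set of $c\in GX$ with $c(\pm\infty)\in\Lambda$. We give $\Omega=\Gamma\backslash\tilde\Omega$ the quotient metric. The set $Q=\{c(0):c\in\tilde\Omega\}$ is closed and quasi-convex, and it accumulates at infinity exactly on $\Lambda$.

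A loxodromic element $h$ has repelling and attracting fixed points $h^-,h^+$ and translation length $\ell(h)$. We use the following classical facts; see \cite[\S8.2]{Gro} and \cite{Tuk}. The set $\Lambda$ is perfect, and every orbit in $\Lambda$ is dense. The action on $\Lambda^{(2)}$ is topologically transitive, and the pairs $(h^-,h^+)$ are dense in $\Lambda^{(2)}$. Two loxodromic elements with one common fixed point have both fixed points in common.

The kernel of the action on $\Lambda$ is finite, so it fixes $Q$ pointwise. Replacing $X$ by the fixed set of this kernel, and $\Gamma$ by the quotient group, does not change $\Omega$. \emph{We therefore assume that $\Gamma$ acts faithfully on $\Lambda$.}

\subsection{Geometric lemmas}

For $A\ge1$, an \emph{$A$-quasi-geodesic} is a finite or infinite sequence $(a_n)$ in $X$ with $|m-n|/A-A\le d(a_m,a_n)\le A|m-n|$. It has initial and terminal points in $X\cup\partial X$. We recall three standard facts. The first is the Morse lemma \cite[III.H]{BH}, the second follows from it, and the third follows by comparison with $\mathbb H^2$.

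\begin{itemize}
\item[(G1)] An $A$-quasi-geodesic is within Hausdorff distance $R(A)$ of the geodesic with the same endpoints. In particular, $A$-quasi-geodesics whose endpoints converge to two distinct boundary points all meet a fixed bounded set.
\item[(G2)] Suppose that $A$-quasi-geodesics $q_n$ pass through $x_n$ and later through $y_n$, where $x_n\to\xi$, $y_n\to\eta$ and $\xi\ne\eta$ lie in $\partial X$. Then the initial points of $q_n$ tend to $\xi$, and the terminal points tend to $\eta$.
\item[(G3)] If points $c(s)$ and $c(s')$ of a geodesic are within distance $R$ of a geodesic segment or line $c'$, then $d(c(t),c')\le C(R)e^{-\min\{t-s,\,s'-t\}}$ for $s\le t\le s'$.
\end{itemize}

The next lemma determines where we will place the bottleneck.

\begin{lem}\label{l.marker}
There is a pair $(\xi_*,\eta_*)\in\Lambda^{(2)}$ with a neighborhood $W$ such that $\gamma(\xi_*,\eta_*)\in W$ only for $\gamma=1$.
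\end{lem}

\begin{proof}
Among the stabilizers of points of $\tilde\Omega$, all of which are finite, let $H$ have least order. The stabilizer of a point contains the stabilizers of all nearby points. Hence the points with stabilizer $H$ form an open flow-invariant set. It contains all geodesics from $U$ to $U'$, for some disjoint non-empty open $U,U'\subset\Lambda$. Choose a loxodromic $h$ with $(h^-,h^+)\in U\times U'$. Since $H$ is the pointwise stabilizer of the axis of $h$, it is normalized by $h$. Thus $H$ fixes every point of $\bigcup_{n\ge0}h^nU\supset\Lambda\setminus\{h^+\}$, and so $H$ is trivial.

Let $\xi_*=h^-$, and choose $\eta_*\in U'\cap\Gamma h^+$ different from $h^+$. A geodesic $c_*$ from $\xi_*$ to $\eta_*$ has trivial stabilizer. It shares exactly one endpoint with the axis of $h$, so its image in $\Omega$ is not periodic. In both time directions, this image converges to the closed orbit defined by $h$.

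If the lemma fails for this pair, there are $\gamma_n\ne1$ and $t_n\in\R$ with $\gamma_ng_{t_n}c_*\to c_*$. The times $t_n$ are bounded, since otherwise the image of $c_*$ would lie on that closed orbit. By discreteness, we may assume that $t_n\to t$ and that $\gamma_n=\gamma$ is constant. Then $\gamma g_tc_*=c_*$. Non-periodicity gives $t=0$, and so $\gamma=1$, a contradiction.
\end{proof}

\section{Metric Anosov flows}\label{s.anosov}

In this section, we prove Theorem \ref{t.anosov}. We start from an arbitrary Markov coding and slide its base along the flow onto level sets of Whitney functions.

\subsection{Synchronizing nearby orbits}

We use the definition in \cite[\S3.1]{CLT}. A continuous flow on a compact metric space is \emph{metric Anosov} if there are continuous maps $(x,y)\mapsto\langle x,y\rangle\in Y$ and $(x,y)\mapsto v(x,y)\in\R$, defined near the diagonal, and constants $C,\lambda,\delta_0>0$, as follows. The bracket commutes locally with the flow, and satisfies $\langle x,x\rangle=x$ and $\langle\langle x,y\rangle,z\rangle=\langle x,\langle y,z\rangle\rangle=\langle x,z\rangle$. Let $W^{ss}(x)$ be the set of $z$ with $d(x,z)<\delta_0$, $z=\langle z,x\rangle$ and
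\[
d(\phi_tx,\phi_tz)\le Ce^{-\lambda t}d(x,z)\quad\text{for }t\ge0.
\]
Define $W^{uu}(x)$ in the same way, using $z=\langle x,z\rangle$ and $\phi_{-t}$. Then $v(x,y)$ is the only small $t$ for which $W^{uu}(\phi_tx)$ meets $W^{ss}(y)$, and the intersection is $\{\langle x,y\rangle\}$.

\begin{thm}[{\cite[Theorem 1]{Pol}; see \cite[\S3]{CLT}}]\label{t.pollicott}
A metric Anosov flow without fixed points has a Markov coding with continuous roof function.
\end{thm}

Fix such a flow, and let $\tau,\alpha,K$ be as in Lemma \ref{l.whitney}. If $\delta>0$ is small enough, then the following hold whenever $d(x,y)\le\delta$, with $z=\langle x,y\rangle$ and $v=v(x,y)$.
\begin{itemize}
\item[(P1)] We have $|v|\le\alpha$, and both $d(\phi_tz,\phi_ty)$ and $d(\phi_{-t}z,\phi_{v-t}x)$ are at most $\alpha e^{-\lambda t}$ for $t\ge0$.
\item[(P2)] For small $s,t$, we have $\langle\phi_sx,\phi_ty\rangle=\phi_tz$ and $v(\phi_sx,\phi_ty)=v+t-s$.
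\end{itemize}
Indeed, (P1) follows from continuity, since $v(x,x)=0$. For (P2), it suffices to treat the cases $t=0$ and $s=t$. The first follows from uniqueness of $v$. In the second, the bracket commutes with the flow. So $\phi_tz$ is backward asymptotic to both $\phi_{t+v}x$ and $\phi_{t+v'}x$, where $v'=v(\phi_tx,\phi_ty)$, and \eqref{e.nodrift} gives $v'=v$. We fix this $\delta$.

Our regularity arguments use only (P1) and (P2). They therefore also apply with the variant of the contraction estimate in \cite{DT26}, which has a power of $d(x,z)$ on the right. The next lemma is a form of \cite[Lemma 1.5]{Bow}. We include the proof to show that it uses no regularity of the flow.

\begin{lem}\label{l.sync}
Let $I$ be an interval with endpoints $-\infty\le a<b\le\infty$. Suppose that $h:I\to\R$ is continuous and $d(\phi_tx,\phi_{h(t)}y)\le\delta$ on $I$. Then there is $w\in\R$ such that for all $t\in I$,
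\[
|h(t)-t-w|\le\alpha\quad\text{and}\quad d(\phi_tx,\phi_{t+w}y)\le\alpha\big(e^{-\lambda(t-a)}+e^{-\lambda(b-t)}\big).
\]
\end{lem}

\begin{proof}
By (P2), the quantities
\[
z=\phi_{-t}\langle\phi_{h(t)}y,\phi_tx\rangle\quad\text{and}\quad w=h(t)-t+v(\phi_{h(t)}y,\phi_tx)
\]
are locally constant in $t$, hence constant. The first inequality follows from (P1). Let $a'\le t\le b'$ be points of $I$. Applying (P1) at time $a'$ gives $d(\phi_tz,\phi_tx)\le\alpha e^{-\lambda(t-a')}$. Applying it at time $b'$ gives $d(\phi_tz,\phi_{t+w}y)\le\alpha e^{-\lambda(b'-t)}$. Now let $a'\to a$ and $b'\to b$.
\end{proof}

\subsection{Moving the base of a coding}

\begin{proof}[Proof of Theorem \ref{t.anosov}(1) and (2)]
Consider any Markov coding, with base map $\pi_0:\Sigma\to Y$ and roof $\rho_0$. One exists by Theorem \ref{t.pollicott}. Partition $\Sigma$ into cylinders according to the coordinates in $[-N,N]$. Choose a point in the $\pi_0$-image of each cylinder, and let $p(\ux)$ be the point chosen for the cylinder containing $\ux$.

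As $N\to\infty$, the distance $d_\tau(\pi_0\ux,p(\ux))$ tends to zero uniformly. So for large $N$, Lemma \ref{l.whitney} gives a unique $u(\ux)\in[-\alpha,\alpha]$ with $\theta_{p(\ux)}(\phi_{u(\ux)}\pi_0\ux)=0$. The function $u$ is continuous, and $|u(\ux)|\le Kd_\tau(\pi_0\ux,p(\ux))$. Set
\[
\pi(\ux)=\phi_{u(\ux)}\pi_0(\ux),\qquad\rho=\rho_0+u\circ\sigma-u.
\]
We fix $N$ so large that $r:=\min\rho>0$ and $d(\pi\ux,p(\ux))\le\alpha$ for all $\ux$. Since $\rho$ and $\rho_0$ are cohomologous, their suspension flows are conjugate, and this conjugacy carries $\hat\pi$ to the original coding. Thus $\hat\pi:\Sigma^\rho\to Y$ is a Markov coding.

By uniform continuity, there is $N'\ge N$ such that $d(\phi_{s\rho(\ux)}\pi\ux,\phi_{s\rho(\uy)}\pi\uy)\le\delta$ for all $s\in[0,1]$ whenever $\ux,\uy$ agree on $[-N',N']$. Suppose that $\ux,\uy$ agree on $[-N'-n,N'+n]$, where $nr\ge\max\rho+\tau$. Let $h$ be the piecewise linear function with $h(0)=0$ which sends the successive return times of $(\ux,0)$ to the base to those of $(\uy,0)$. Then $d(\phi_t\pi\ux,\phi_{h(t)}\pi\uy)\le\delta$ for $|t|\le nr$. Lemma \ref{l.sync} gives $w$ with
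\begin{equation}\label{e.close}
d(\phi_t\pi\ux,\phi_{t+w}\pi\uy)\le C_1e^{-\lambda rn}\quad\text{for }0\le t\le\max\rho+\tau,
\end{equation}
where $C_1$ is independent of $\ux,\uy,n$. Put $w'=w+\rho(\ux)-\rho(\uy)$. The first inequality of Lemma \ref{l.sync}, at $t=0$ and at $t=\rho(\ux)$, gives $|w|,|w'|\le\alpha$.

The points $\pi\ux$ and $\pi\uy$ lie in the zero set of the same function $\theta_p$, within $\alpha$ of $p$. By Lemma \ref{l.whitney}(3) and \eqref{e.close},
\[
|w|\le Kd_\tau(\pi\ux,\phi_w\pi\uy)\le KC_1e^{-\lambda rn}.
\]
The same reasoning applies to $\pi\sigma\ux$ and $\pi\sigma\uy$. Since $\phi_{w'}\pi\sigma\uy=\phi_{\rho(\ux)+w}\pi\uy$, it gives $|w'|\le KC_1e^{-\lambda rn}$. Hence $|\rho(\ux)-\rho(\uy)|\le2KC_1e^{-\lambda rn}$, which proves (1).

If \eqref{e.orbits} holds, then for $0\le s\le\rho(\ux)$ and $0\le t\le\rho(\uy)$, \eqref{e.close} gives
\[
d(\phi_s\pi\ux,\phi_t\pi\uy)\le C_1e^{-\lambda rn}+C\big(|s-t|+KC_1e^{-\lambda rn}\big)^\gamma,
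\]
so $\hat\pi$ is H\"older. Conversely, suppose there is a strong Markov coding. An orbit segment shorter than the minimum of the roof is the image of at most two vertical segments. This gives \eqref{e.orbits} for small $t$, and hence for all $t$ because $Y$ is bounded.
\end{proof}

\subsection{Changing the metric}

The following construction is in the spirit of Fried's metrics for Smale spaces \cite{Fri}, with an average in time to control the flow direction.

\begin{proof}[Proof of Theorem \ref{t.anosov}(3)]
Let $\Delta=\diam(Y,d)$, and define
\[
\hat d(x,y)=\sup_{f,\,b}\left|\int_0^b\big(f(\phi_tx)-f(\phi_ty)\big)\,dt\right|,\qquad
d'(x,y)=\sup_{s\in\R}e^{-\lambda|s|}\hat d(\phi_sx,\phi_sy),
\]
where $f$ ranges over $1$-Lipschitz functions and $b$ over $[0,1]$. Taking $f=d(\cdot,x)$ and $b$ small shows that $\hat d$ separates points. Also $\hat d(x,y)\le\max_{0\le t\le1}d(\phi_tx,\phi_ty)\le\Delta$. So $\hat d$ and $d'$ are continuous metrics on a compact space, and they induce its topology. Moreover, $\hat d(x,\phi_tx)\le\Delta|t|$, because the integral in question equals $\int_0^t(f(\phi_sx)-f(\phi_{b+s}x))\,ds$. Therefore
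\[
d'(\phi_sx,\phi_ty)\le e^{\lambda|s|}d'(x,y)+\Delta|s-t|,
\]
and the flow is Lipschitz for $d'$.

We check contraction on stable sets; the unstable case is symmetric. Let $y\ne z$ be forward asymptotic, with $d(\phi_ty,\phi_tz)\le\delta$ for $t\ge0$. Let $a\le0$ be the left endpoint of the maximal interval containing $[0,\infty)$ on which this inequality holds. Apply Lemma \ref{l.sync} on that interval with $h(t)=t$. By \eqref{e.nodrift} we have $w=0$, so $d(\phi_ty,\phi_tz)\le\alpha e^{-\lambda(t-a)}$ there. Thus $a$ is finite, and $d(\phi_ay,\phi_az)=\delta$. By compactness, $\hat d(\phi_ay,\phi_az)\ge c_0$ for a uniform $c_0>0$, so $d'(y,z)\ge c_0e^{\lambda a}$. With $C_2=\max\{\alpha,\Delta\}$, we have $\hat d(\phi_sy,\phi_sz)\le C_2e^{-\lambda(s-a)}$ for every $s\in\R$. Hence
\[
d'(\phi_ty,\phi_tz)\le C_2\sup_se^{-\lambda|s-t|}e^{-\lambda(s-a)}=C_2e^{-\lambda(t-a)}\le\frac{C_2}{c_0}e^{-\lambda t}d'(y,z).
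\]

We keep the same bracket and the same function $v$. By this estimate, for nearby $x,y$, the point $\langle x,y\rangle$ lies in the sets $W^{uu}(\phi_{v(x,y)}x)$ and $W^{ss}(y)$ defined using $d'$. If $z$ lies in the new $W^{uu}(\phi_tx)\cap W^{ss}(y)$ with $t$ small, then $z=\langle\phi_tx,\langle z,y\rangle\rangle=\langle\phi_tx,y\rangle=\langle x,y\rangle$, and $t=v(x,y)$ by \eqref{e.nodrift}. So the flow is metric Anosov for $d'$. It has a strong Markov coding by part (2).

Finally, suppose that $|\varphi(x)-\varphi(y)|\le Hd(x,y)^\gamma$ with $\gamma\le1$, and let $\bar\varphi=\int_0^1\varphi\circ\phi_t\,dt$. For $\epsilon>0$, the function $x\mapsto\min_y(\varphi(y)+H\epsilon^{\gamma-1}d(x,y))$ is $H\epsilon^{\gamma-1}$-Lipschitz and is within $H\epsilon^\gamma$ of $\varphi$. Thus $|\bar\varphi(x)-\bar\varphi(y)|\le2H\epsilon^\gamma+H\epsilon^{\gamma-1}\hat d(x,y)$. Taking $\epsilon=d'(x,y)$ gives the bound $3Hd'(x,y)^\gamma$.
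\end{proof}

\section{Minimal paths and H\"older properties}\label{s.paths}

In this section, we prove Theorem \ref{t.main}. We fix $(\xi_*,\eta_*)$ and $W$ as in Lemma \ref{l.marker}, and a geodesic $c_*$ from $\xi_*$ to $\eta_*$.

\subsection{A graph with a bottleneck}

Choose a maximal $1$-separated subset of $\Gamma\backslash Q$, and let $V_0\subset Q$ contain one lift of each of its points. Our vertex set is $V=\Gamma\times V_0$, on which $\Gamma$ acts freely. The vertex $(\gamma,q)$ is located at $\gamma q\in X$, and $d(a,b)$ denotes the distance between the locations of $a$ and $b$. Distinct vertices may have the same location. Each bounded subset of $X$ contains finitely many vertices, and each point of $Q$ is within $1$ of a vertex.

Suppose that $Q$ is $k_0$-quasi-convex, and let $D=2k_0+3$. We put an \emph{ordinary edge} from $a$ to $b$ whenever $a\ne b$ and $d(a,b)\le D$. Let $d_V$ be the resulting graph metric. Subdividing a geodesic segment into pieces of length at most $1$ shows that
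\begin{equation}\label{e.qi}
d(a,b)/D\le d_V(a,b)\le d(a,b)+1.
\end{equation}
By (G1), there is an integer $R_0$ such that every $d_V$-geodesic from $\xi_*$ to $\eta_*$ passes within $d_V$-distance $R_0$ of every vertex located within $1$ of $c_*$. Let $S=4R_0+1$.

Let $L$ be a large number, to be fixed below. Choose vertices $a_*$ and $b_*$ within $1$ of $c_*(-L)$ and $c_*(L)$ respectively. We assume that $n_*:=d_V(a_*,b_*)\ge2S$. Add a directed edge $e_*$ from $a_*$ to $b_*$, together with all its $\Gamma$-translates, and call these edges \emph{shortcuts}. Ordinary edges have cost $1$, shortcuts have cost $n_*-S$, and the cost of a path is the sum of the costs of its edges. The resulting directed graph is locally finite.

Since $\Gamma$ acts freely on $V$, we can totally order the edges leaving each vertex in a $\Gamma$-invariant way. For distinct finite paths $u,u'$ with the same endpoints, write $u\prec u'$ if $u$ has smaller cost, or if the costs agree and $u$ takes the smaller edge at the first place where the paths differ. This order is preserved by adding a common prefix or suffix.

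\begin{defn}
The \emph{minimal path} $[a,b]$ is the $\prec$-least path from $a$ to $b$. An infinite path is minimal if all its finite subpaths are. A finite path is \emph{almost minimal} if it is minimal, or becomes minimal when its last edge is removed.
\end{defn}

Subpaths and $\Gamma$-translates of minimal paths are minimal. The \emph{expansion} of a path is obtained by replacing each shortcut by a $d_V$-geodesic with the same endpoints.

\begin{lem}\label{l.expand}
Expansions of minimal paths are $A_1$-quasi-geodesics, with $A_1$ independent of $L$.
\end{lem}

\begin{proof}
Consider a subpath of such an expansion, from $a$ to $b$, with $n$ edges. It overlaps $k\le n/n_*+2$ expanded shortcuts. Extend it to a path with $n'$ edges by completing any partial shortcuts at its ends. The result is the expansion of a minimal path of cost $n'-kS$, so its endpoints are at $d_V$-distance at least $n'-kS$. Therefore $d_V(a,b)\ge n-kS\ge n/2-2S$, and we apply \eqref{e.qi}.
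\end{proof}

\begin{lem}\label{l.bottleneck}
If $L$ is large enough, every minimal path from $\xi_*$ to $\eta_*$ contains $e_*$.
\end{lem}

\begin{proof}
By Lemma \ref{l.expand} and (G2), if $L$ is large then every bi-infinite minimal path containing $e_*$ has its pair of endpoints in $W$. Let $q$ be a minimal path from $\xi_*$ to $\eta_*$. If $q$ contains a shortcut $\gamma e_*$, then $\gamma^{-1}q$ contains $e_*$. So $\gamma^{-1}(\xi_*,\eta_*)\in W$, and $\gamma=1$.

It remains to exclude the case that $q$ contains no shortcut. Then $q$ is a $d_V$-geodesic, so it has vertices $a,b$ with $d_V(a,a_*)\le R_0$ and $d_V(b,b_*)\le R_0$. For large $L$, (G2) shows that $a$ precedes $b$. The part of $q$ from $a$ to $b$ costs at least $n_*-2R_0$. But there is a path from $a$ to $b$ through $e_*$ of cost at most $2R_0+n_*-S<n_*-2R_0$, a contradiction.
\end{proof}

We now fix $L$. The edges have bounded length in $X$, and $[a,b]$ has at most $d_V(a,b)$ edges. Hence there is $A\ge1$ such that all minimal and almost minimal paths are $A$-quasi-geodesics. Let $R=R(A)$.

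We will use the following compactness property. If $q_n$ are minimal paths whose endpoints converge to $(\xi,\eta)\in\Lambda^{(2)}$, then, after reindexing, a subsequence converges edge by edge to a minimal path from $\xi$ to $\eta$. Indeed, the $q_n$ meet a fixed finite set of vertices by (G1), local finiteness gives a bi-infinite limit, and (G2) identifies its endpoints.

\subsection{Follower sets}

The \emph{follower set} $F(u)$ of a finite minimal path $u$ is the set of finite paths $w$, including the empty path at the end of $u$, such that $uw$ is minimal. The next lemma is the shortlex version of Cannon's cone type argument \cite{Can,Eps}.

\begin{lem}\label{l.finite}
For each vertex $a$, the minimal paths ending at $a$ have only finitely many distinct follower sets.
\end{lem}

\begin{proof}
Let $u=[o,a]$. For each vertex $b$ with $d(a,b)\le2R$, record the integer $\cost[o,b]-\cost u$, whose absolute value is at most $d_V(a,b)$. Also record which of the following holds: $u$ is a prefix of $[o,b]$; $[o,b]$ is a proper prefix of $u$; the two paths branch and $u$ takes the smaller edge; they branch and $u$ takes the larger edge. Call these data the \emph{type} of $u$. There are finitely many types.

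Let $w$ and $w'$ be paths starting at $a$ and $b$ respectively, with a common terminal vertex. Whether $[o,b]w'\prec uw$ depends only on $w$, $w'$ and the type of $u$. Indeed, these determine the difference of the costs. Suppose the costs agree. In the first case above, $[o,b]=u[a,b]$, and we compare $[a,b]w'$ with $w$. In the second, $u=[o,b][b,a]$, and we compare $w'$ with $[b,a]w$. In the other two cases, the type decides.

Suppose that $u=[o,a]$ and $u'=[o',a]$ have the same type but different follower sets. Let $w$ be a shortest path lying in only one of these sets, say $w\in F(u')\setminus F(u)$. Then $uw$ is almost minimal but not minimal. By (G1), the minimal path with the same endpoints passes through a vertex $b$ with $d(a,b)\le2R$, so it has the form $[o,b]w'$. Since $[o,b]w'\prec uw$, we also have $[o',b]w'\prec u'w$. This contradicts $w\in F(u')$.
\end{proof}

The bottleneck provides synchronizing words, in the sense of \cite[Chapter 3]{LM}.

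\begin{lem}\label{l.magic}
There are a neighborhood $W_*$ of $(\xi_*,\eta_*)$ in $\Lambda^{(2)}$ and an integer $N$ with the following property. Every bi-infinite minimal path with endpoints in $W_*$ contains $e_*$, and its subpath $m$ consisting of $e_*$ and $N$ edges on each side satisfies $F(um)=F(m)$ whenever $um$ is minimal.
\end{lem}

\begin{proof}
By Lemma \ref{l.bottleneck} and the compactness property, there are neighborhoods $U^-,U^+$ of $\xi_*,\eta_*$ in $X\cup\partial X$ such that every minimal path from $U^-$ to $U^+$, finite or infinite, contains $e_*$. Take $W_*\subset U^-\times U^+$. As $W_*$ shrinks and $N\to\infty$, the endpoints of $m$ tend uniformly to $\xi_*$ and $\eta_*$, by (G1). By (G2), we can therefore choose $W_*$ and $N$ so that every almost minimal path containing any such $m$ runs from $U^-$ to $U^+$.

Clearly $F(um)\subset F(m)$. Suppose that $w$ is a shortest element of $F(m)\setminus F(um)$, and write $m=m_1e_*m_2$. The path $umw$ is almost minimal, so its endpoints $o,o'$ lie in $U^-,U^+$. Hence $[o,o']=[o,a_*]\,e_*\,[b_*,o']$. But $um_1$ and $m_2w$ are minimal, being subpaths of $um$ and $mw$. Thus $[o,o']=umw$, a contradiction.
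\end{proof}

Let $\tilde\AAA$ be the directed graph whose vertices, called \emph{states}, are the follower sets. The state $F(u)$ lies over the terminal vertex of $u$. For each edge $e\in F(u)$, there is a transition labeled $e$ from $F(u)$ to $F(ue)=\{w:ew\in F(u)\}$. So a finite path in $\tilde\AAA$ is determined by its initial state and its label, and the label is minimal. By Lemma \ref{l.finite}, $\tilde\AAA$ is locally finite.

Let $\tilde\Sigma$ be the space of bi-infinite paths in $\tilde\AAA$. Every finite minimal path is the label of a path starting at the follower set of an empty path. By Lemma \ref{l.finite} and a diagonal argument, every bi-infinite minimal path is also a label. By the compactness property, every pair in $\Lambda^{(2)}$ is therefore the pair of endpoints of the label of some $\ux\in\tilde\Sigma$.

The group $\Gamma$ acts freely on the states, so $\tilde\AAA$ covers the locally finite graph $\AAA=\Gamma\backslash\tilde\AAA$. Let $\Sigma_1=\Gamma\backslash\tilde\Sigma$ be the Markov shift defined by $\AAA$. Points of $\Sigma_1$ which agree on $[-n,n]$ have lifts to $\tilde\Sigma$ which agree on $[-n,n]$.

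\subsection{H\"older properties}

Let $\ux\in\tilde\Sigma$, and let $a_n$ be the initial vertex of the label of $x_n$. Let $c\in\tilde\Omega$ have the same endpoints as $(a_n)$, and let $c(t_n)$ be the point of $c$ nearest to $a_n$. Nearest point projection is $1$-Lipschitz, so
\[
d(a_n,c(t_n))\le R,\qquad|t_{n+1}-t_n|\le A,\qquad|t_m-t_n|\ge|m-n|/A-A-2R.
\]
Fix an integer $M\ge2A(A+R)$. For $k\ge M$, the numbers $t_{n+k}-t_n$ have absolute value at least $A$. They change by at most $A$ at each step, and they tend to $+\infty$. Hence
\begin{equation}\label{e.progress}
t_m-t_n\ge A\quad\text{whenever }m\ge n+M.
\end{equation}
We parametrize $c$ so that $t_0+\dots+t_{M-1}=0$, and define
\[
\pi(\ux)=c,\qquad\rho(\ux)=\frac{t_M-t_0}{M}\in\Big[\frac AM,A\Big].
\]
Then $\pi(\sigma\ux)=g_{\rho(\ux)}\pi(\ux)$. Since $|t_0|\le AM$, we also have
\begin{equation}\label{e.base}
d(c(0),a_0)\le R+AM.
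\end{equation}

\begin{prop}\label{p.holder}
There are $C>0$ and $\beta<1$ such that if $\ux,\ux'\in\tilde\Sigma$ agree on $[-n,n]$, where $n\ge0$, then $|\rho(\ux)-\rho(\ux')|+d_{GX}(\pi\ux,\pi\ux')\le C\beta^n$.
\end{prop}

\begin{proof}
We use primes for the objects associated to $\ux'$. All implied constants depend only on $A,R,M$. By \eqref{e.base},
\begin{equation}\label{e.crude}
d(c(t),c'(t))\le2(R+AM)+2|t|.
\end{equation}
So we may assume that $n$ is large, and in particular that $j:=\lfloor n/2\rfloor\ge M$. The points $c(t_{\pm n})$ are within $2R$ of $c'$, and the points $c'(t'_{\pm n})$ are within $2R$ of $c$. By \eqref{e.progress} and (G3), there is $\epsilon=O(e^{-An/(2M)})$ such that
\[
d(c(t_k),c')\le\epsilon\quad\text{and}\quad d(c'(t_k'),c)\le\epsilon\qquad\text{for }|k|\le j.
\]
For such $k$, choose a point $q$ on $c$ within $\epsilon$ of $c'(t_k')$. Then
\[
d(a_k,q)\le d(a_k,c')+\epsilon\le d(a_k,c(t_k))+2\epsilon.
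\]
The $\CAT(0)$ inequality for projection onto a convex set gives
\[
d(q,c(t_k))^2\le d(a_k,q)^2-d(a_k,c(t_k))^2\le4R\epsilon+4\epsilon^2.
\]
Therefore $d(c(t_k),c'(t_k'))=O(\sqrt\epsilon)$ for $|k|\le j$.

For $0\le k\le j$, \eqref{e.progress} gives $t_k-t_{-j}=d(c(t_k),c(t_{-j}))$, and likewise for $c'$. Hence
\[
t_k-t_k'=t_{-j}-t'_{-j}+O(\sqrt\epsilon).
\]
The left side has average zero over $0\le k<M$. So $t_k-t_k'=O(\sqrt\epsilon)$ for $k=-j$ and for $0\le k\le j$. This proves the estimate for $\rho$. It also shows that $d(c(t),c'(t))=O(\sqrt\epsilon)$ at $t=t_{\pm j}$, and thus on $[t_{-j},t_j]$ by convexity. Since $t_j$ and $-t_{-j}$ grow linearly in $n$, \eqref{e.crude} shows that the rest of the integral defining $d_{GX}(c,c')$ is exponentially small.
\end{proof}

The map $\pi$ is $\Gamma$-equivariant and $\rho$ is $\Gamma$-invariant, so we obtain a semi-conjugacy $\hat\pi:\Sigma_1^\rho\to\Omega$. By Proposition \ref{p.holder} and the Lipschitz property of $(g_t)$, both $\rho$ and $\hat\pi$ are H\"older. The map $\hat\pi$ is surjective because every pair of endpoints occurs. By \eqref{e.base} and Lemma \ref{l.finite}, only finitely many symbols $x_0$ occur in the preimage of a compact set. Since $\AAA$ is locally finite, $\hat\pi$ is proper.

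\subsection{Fibers of the coding}

For $c\in\tilde\Omega$, a \emph{code of $c$} is an element of $\tilde\Sigma$, taken up to shift, whose label runs from $c(-\infty)$ to $c(+\infty)$. The flow line of a code in $\tilde\Sigma^\rho$ maps bijectively onto the flow line of $c$. So the number of preimages of $\Gamma c\in\Omega$ is at most the number of codes of $c$. We count codes by a version of Bowen's argument excluding diamonds; compare \cite[\S8.1]{LM}.

\begin{lem}\label{l.count}
For each compact $E\subset\Omega$, there is $J$ such that $c$ has at most $J^2$ codes whenever $\Gamma c$ recurs to $E$.
\end{lem}

\begin{proof}
By Lemma \ref{l.finite} and equivariance, there is a bound $J$ on the number of states over vertices within $R$ of $c(T)$, valid whenever $\Gamma g_Tc\in E$. Choose such times $T_j$, with $T_j\to\pm\infty$ as $j\to\pm\infty$. For each code of $c$ and each $j$, choose a state of the code over a vertex within $R$ of $c(T_j)$.

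For large $j$, the state chosen for $-j$ precedes the state chosen for $j$, and the segments between these states exhaust the code as $j\to\infty$. Each such segment is determined by its two end states, because its label is the minimal path between the underlying vertices. Thus finitely many distinct codes have distinct pairs of states when $j$ is large. There are at most $J^2$ pairs.
\end{proof}

Let $\tilde O\subset\tilde\Omega$ be a bounded non-empty open set of geodesics with endpoints in $W_*$, and let $O$ be its image in $\Omega$.

\begin{lem}\label{l.unique}
If $\Gamma c$ recurs to $O$, then $c$ has only one code.
\end{lem}

\begin{proof}
Choose $T_j$ and $\gamma_j$ with $g_{T_j}c\in\gamma_j\tilde O$ and $T_j\to\pm\infty$ as $j\to\pm\infty$. By Lemma \ref{l.magic}, the label of any code of $c$ contains every edge $\gamma_je_*$. This edge is at bounded distance from $c(T_j)$, so these edges go out to both ends of the label. The minimal path between two of them is unique. Hence all codes of $c$ have the same label.

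Let $m_j$ be the subpath of this label consisting of $\gamma_je_*$ and $N$ edges on each side. In any code, the state at the start of $m_j$ is $F(u)$ for some $u$ with $um_j$ minimal. By Lemma \ref{l.magic}, the state at the end of $m_j$ is $F(um_j)=F(m_j)$. This state and the label determine all later states. Now let $j\to-\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
It remains to pass to an irreducible component. For non-empty open $U,U'\subset\Omega$, the set of points of $U$ whose orbit meets $U'$ is open and non-empty, and so contains a periodic point, by \S\ref{s.groups}. Thus the points which visit $U'$ after any given time form a dense open set. By Baire's theorem, some $z\in\Omega$ has $\omega$-limit set equal to $\Omega$.

Let $(\ux,t)$ be a preimage of $z$. By properness, some symbol occurs infinitely often in $(x_n)_{n\ge0}$. So $x_n$ lies in a single strongly connected component of $\AAA$ for all large $n$. Let $\Sigma\subset\Sigma_1$ be the Markov shift of this component. Any $y\in\Omega$ is a limit of points $g_{T_j}z$ with $T_j\to\infty$. By properness, the corresponding points on the orbit of $(\ux,t)$ have a convergent subsequence. Its limit lies in $\Sigma^\rho$ and maps to $y$.

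The restriction of $\hat\pi$ to the closed set $\Sigma^\rho$ is therefore surjective, proper and H\"older. Lemmas \ref{l.count} and \ref{l.unique} give the fiber counts in (1) and (2). By irreducibility, the points which recur to the non-empty open set $\hat\pi^{-1}(O)$ are residual in $\Sigma^\rho$. Finally, since $\hat\pi$ is proper and surjective, $\Omega$ is compact exactly when $\Sigma$ is, that is, when the alphabet is finite. In that case, (1) with $E=\Omega$ bounds all fibers. This proves (3).
\end{proof}

\section{Two examples}\label{s.examples}

\begin{proof}[Proof of Theorem \ref{t.sharp}(1)]
Let $(Y,d)$ be the space of geodesics of a wedge of two circles of length $1$. Its geodesic flow is transitive and metric Anosov \cite[\S3.1]{CLT}. The time elapsed since a visit to the vertex defines a continuous map $p:Y\to\R/\Z$ with $p(g_ty)=p(y)+t$. Let $\psi$ be an increasing concave function with $\psi(0)=0$ and $\psi(r)=1/\log(1/r)$ for small $r>0$. Then
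\[
d_\psi(x,y)=d(x,y)+\psi\big(d_{\R/\Z}(p(x),p(y))\big)
\]
is a metric inducing the same topology. Points which are forward or backward asymptotic have the same value of $p$. So $d_\psi=d$ on strong stable and strong unstable sets, and the flow is metric Anosov for $d_\psi$. Since $d_\psi(y,g_ty)\ge1/\log(1/t)$ for small $t>0$, condition \eqref{e.orbits} fails. By Theorem \ref{t.anosov}(2), there is no strong Markov coding.
\end{proof}

For the second example, recall that a separable metric space is \emph{countable-dimensional} if it is a countable union of zero-dimensional subspaces. A metric space which is the image of a zero-dimensional separable metric space under a closed, continuous, finite-to-one map is countable-dimensional \cite{Nag}. The Hilbert cube is not countable-dimensional; see \cite{Eng}.

\begin{proof}[Proof of Theorem \ref{t.sharp}(2)]
Consider the Klein model of infinite-dimensional real hyperbolic space in the open unit ball of $\ell^2$. In the unit sphere, choose a topological copy $I$ of the Hilbert cube and a point $\xi\notin I$. The closed convex hull of $I\cup\{\xi\}$ in $\ell^2$ is compact. Its intersection $X_0$ with the open ball is therefore a proper $\CAT(-1)$ space.

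Attach a circle of length $1$ at each point of a maximal $1$-separated subset of $X_0$. The result is proper and locally $\CAT(-1)$. Let $X$ be its universal cover and $\Gamma$ its fundamental group, which is free of infinite rank. A lift of $X_0$ is convex in $X$, and each of its points is within $1$ of the axis of an element of $\Gamma$. Its boundary is thus contained in $\Lambda$. The geodesics of $X_0$ from $\xi$ to points of $I$, based at their Euclidean midpoints, form a Hilbert cube in $\Omega$. So $\Omega$ is not countable-dimensional.

On the other hand, binary expansion of the relative height $t/\rho(\ux)$ presents any suspension $\Sigma^\rho$ as a closed finite-to-one image of the zero-dimensional space $\Sigma\times\{0,1\}^{\mathbb N}$. Proper maps between metric spaces are closed, so any proper finite-to-one image of $\Sigma^\rho$ is countable-dimensional.
\end{proof}

\section{Applications of the codings}\label{s.applications}

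We begin with metric Anosov flows. For a transitive flow with a strong Markov coding, each H\"older potential has a unique equilibrium state. It satisfies the Almost Sure Invariance Principle, the Law of the Iterated Logarithm and the Central Limit Theorem for H\"older observables, and it is Bernoulli unless all periods lie in a discrete subgroup of $\R$; see \cite[\S6]{CLT}. Replacing a function $\varphi$ by $\int_0^1\varphi\circ\phi_t\,dt$ changes its orbit integrals by a bounded amount, and so affects neither equilibrium states nor these limit theorems. By Theorem \ref{t.anosov}(3), all these conclusions hold for every transitive metric Anosov flow without fixed points, for functions which are H\"older in the original metric.

For geodesic flows, we use the following results. Let $\Sigma$ be an irreducible Markov shift which is not a single cycle, and let $\rho$ be H\"older and bounded away from zero and infinity.

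\begin{itemize}
\item[(a)] A bounded H\"older potential of finite pressure on $\Sigma^\rho$ has at most one equilibrium state. If it exists, it is ergodic and fully supported. Either it is Bernoulli, or it is the product of a Bernoulli flow and a rotation and all periods of $\Sigma^\rho$ lie in a discrete subgroup of $\R$. This is due to Ledrappier, Lima and Sarig \cite[\S\S3--5]{LLS}.
\item[(b)] Suppose that $\Sigma$ is topologically mixing and has finite entropy. Let $\Phi$ be a bounded H\"older function on $\Sigma$, and define $P_\infty(\Phi)$ using sequences of measures for which the mass of each cylinder tends to zero. If $P_\infty(\Phi)<P(\Phi)$, then $\Phi$ is strongly positively recurrent \cite{RS}. It then has an equilibrium state for which all bounded H\"older functions satisfy the Central Limit Theorem \cite{CS}. These references treat one-sided shifts. The two-sided case follows because a bounded H\"older function is cohomologous, by a bounded function, to a H\"older function depending only on the future; see \cite[\S\S2--3]{LLS}.
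\item[(c)] Let $\psi$ be a bounded function of mean zero on the suspension of an ergodic measure. If $\rho$ and $\ux\mapsto\int_0^{\rho(\ux)}\psi(\ux,t)\,dt$ satisfy the Central Limit Theorem in the base, then $\psi$ satisfies it for the flow \cite{MT}.
\end{itemize}

\begin{proof}[Proof of Corollary \ref{c.applications}]
By Poincar\'e recurrence and Theorem \ref{t.main}(1), every invariant probability measure on $\Omega$ is carried by points with finite fibers. It therefore has an invariant lift, obtained by distributing mass equally over each fiber. For the same reason, projection by $\hat\pi$ preserves the entropy of every invariant probability measure. Thus the equilibrium states of $\varphi$ are exactly the projections of those of the bounded H\"older potential $\varphi\circ\hat\pi$.

By (a), there is at most one of these, and it is ergodic and fully supported. So almost every point recurs to $\hat\pi^{-1}(O)$, and $\hat\pi$ is a measure-theoretic isomorphism by Theorem \ref{t.main}(2). This proves (1).

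For (2), suppose that all periods of $\Sigma^\rho$ lie in $a\Z$. By (a), it suffices to show that $\ell(h)\in a\Z$ for each loxodromic $h\in\Gamma$. If some parametrization of the axis of $h$ lies in $\tilde O$, then its image in $\Omega$ has a unique preimage. That preimage is fixed by the time-$\ell(h)$ map, so $\ell(h)\in a\Z$.

For general $h$, use density of orbits in $\Lambda$ to choose $\gamma,\gamma'\in\Gamma$ and $c\in\tilde O$ with $c(-\infty)=\gamma'h^-$ and $c(+\infty)=\gamma h^+$. For large $n$, the element $h_n=\gamma h^n(\gamma')^{-1}$ is loxodromic, and its axis converges to $c$. Thus $\ell(h_n)\in a\Z$. With $p=\gamma^{-1}c(0)$ and $q=(\gamma')^{-1}c(0)$, we have
\[
\ell(h_n)=d(c(0),h_nc(0))+o(1)=d(p,h^nq)+o(1).
\]
Let $c_h$ be the axis of $h$, and let $s_n=n\ell(h)/2$. By (G3), the distance from $c_h(s_n)$ to the segment from $p$ to $h^nq$ tends to zero. Hence
\[
\ell(h_n)-n\ell(h)=\big(d(p,c_h(s_n))-s_n\big)+\big(d(q,c_h(-s_n))-s_n\big)+o(1).
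\]
The right side converges to a sum of two Busemann functions. Therefore $\ell(h)=\lim_n(\ell(h_{n+1})-\ell(h_n))\in a\Z$.

For (3), we may assume that $\Sigma$ is topologically mixing, by using one of its cyclic classes as the base of the suspension. It has finite entropy because $P(\varphi)<\infty$ and $\varphi$ and $\rho$ are bounded. The function
\[
\Phi(\ux)=\int_0^{\rho(\ux)}\big(\varphi(g_t\pi\ux)-P(\varphi)\big)\,dt
\]
is bounded and H\"older. Let $\nu$ be an invariant probability measure on $\Sigma$, and let $\mu$ be the projection of its normalized suspension. Abramov's formula gives
\[
h_\nu+\int\Phi\,d\nu=\Big(h_\mu+\int\varphi\,d\mu-P(\varphi)\Big)\int\rho\,d\nu.
\]
Thus $P(\Phi)=0$. If the $\nu_n$-mass of every cylinder tends to zero, then $\mu_n(E)\to0$ for every compact $E$, because $\hat\pi$ is proper. Hence $P_\infty(\Phi)\le(P_\infty(\varphi)-P(\varphi))\inf\rho<0$. By (b), $\Phi$ has an equilibrium state, and the displayed identity shows that its suspension projects to $\mu_\varphi$. The Central Limit Theorem follows from (b) and (c).
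\end{proof}

\end{document}
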